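\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Roman{main}}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}\def\bC{\mathbb C}\def\bD{\mathbb D}\def\bT{\mathbb T}
\def\cA{\mathscr A}\def\cB{\mathscr B}\def\cC{\mathscr C}\def\cD{\mathscr D}
\def\cE{\mathscr E}\def\cN{\mathscr N}\def\cO{\mathscr O}\def\cR{\mathscr R}
\def\cT{\mathscr T}\def\fa{\mathfrak a}\def\fm{\mathfrak m}
\def\ve{\varepsilon}\def\lec{\lesssim}\def\gec{\gtrsim}\def\p{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

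\begin{document}

\title[The $A_\infty$ property for DKP operators]{Semi-uniform domains and the $A_\infty$ property for Dahlberg--Kenig--Pipher operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Azzam proved that harmonic measure on a domain with Ahlfors regular boundary is $A_\infty$ exactly when the domain is semi-uniform and its boundary is uniformly rectifiable. Azzam, Hofmann, Martell, Mourgoglou and Tolsa then characterized the weak-$A_\infty$ property. We prove that both characterizations hold in $\R^{d+1}$, $d\ge2$, for every elliptic operator satisfying the Dahlberg--Kenig--Pipher condition. For this class the free boundary direction was known under a Harnack chain assumption, which we remove.

The main step shows that uniform rectifiability follows from the weak-$A_\infty$ property as soon as the mean oscillation of the coefficients satisfies a square Carleson condition. An example shows that the square cannot be replaced by any higher power. The results on connectivity need no regularity of the coefficients.
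\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We ask how much of the geometry of an open set can be recovered from the elliptic measure of a variable coefficient operator, when no connectivity is assumed in advance. Throughout, $\Omega\subseteq\R^{d+1}$ is open, $d\geq2$, $E=\p\Omega$, $\delta(x)=\dist(x,E)$ and $\sigma=\mathscr H^d|_E$. We always assume that $E$ is {\bf Ahlfors--David regular (ADR)}: $\sigma(B)\sim r_B^d$ for balls $B$ centered on $E$ of radius $r_B<\diam E$. The operator is $L=-\dv A\nabla$, where $A$ is real, measurable and not necessarily symmetric, with $|A|\le\Lambda$ and $Ap\cdot p\geq|p|^2/\Lambda$. Its elliptic measure with pole $x$ is $\omega^x=\omega_L^x$.

\begin{definition}
Write $\ell(a,b)$ for the length of a curve between its points $a$ and $b$.
\begin{enumerate}
\item A curve in $\overline\Omega$ from $y$ to $x$ is a {\bf $C$-carrot} if $\ell(y,z)\le C\delta(z)$ at each of its points $z$. It is a {\bf $C$-cigar} if $\min\{\ell(y,z),\ell(z,x)\}\le C\delta(z)$ at each $z$ and $\ell(y,x)\le C|x-y|$.
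\item $\Omega$ is {\bf semi-uniform} if each $x\in\Omega$ is joined to each $\xi\in E$ by a $C$-cigar. It is {\bf uniform} if any two points of $\Omega$ are so joined.
\item $\Omega$ satisfies the {\bf weak local John condition} if, for each $x\in\Omega$, there are $C$-carrots to $x$ from a fixed proportion (for $\sigma$) of $E\cap B(x,C\delta(x))$.
\item $\Omega$ has {\bf corkscrews} if $\Omega\cap B$ contains a ball of radius $cr_B$ whenever $B$ is centered on $E$ and $r_B<\diam E$.
\item $E$ is {\bf uniformly rectifiable (UR)} if, for each such $B$, a fixed proportion of $E\cap B$ is covered by a $C$-Lipschitz image of a ball of radius $r_B$ in $\R^d$.
\end{enumerate}
\end{definition}

Following \cite{Azz21}, we call $\omega_L$ {\bf doubling} if there is $M_0\geq2$ such that, for all $a>0$ and all $B$ centered on $E$,
\begin{equation}\label{doubling}
\omega^x(2B)\le C(a)\,\omega^x(B)\quad\text{whenever }\dist(x,M_0B\cap E)\geq ar_B.
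\end{equation}
It is {\bf $A_\infty$} if, in addition, $\omega^x(F)\le C(a)(\sigma(F)/\sigma(B))^\vartheta\omega^x(B)$ for these poles, for $r_B<\diam E$ and Borel sets $F\subseteq B\cap E$, with some $\vartheta>0$. It is {\bf weak-$A_\infty$} if, for such $B$ and $F$,
\begin{equation}\label{weak}
\omega^x(F)\le C\Big(\frac{\sigma(F)}{\sigma(B)}\Big)^\vartheta\omega^x(2B)\quad\text{for all }x\in\Omega\setminus4B.
\end{equation}
The last condition is the one that governs solvability of the $L^p$ Dirichlet problem for some $p<\infty$; see \cite{HL18,AHMMT20}.

For the Laplacian both properties are understood. Hofmann, Le, Martell and Nystr\"om \cite{HLMN17} showed that weak-$A_\infty$ and corkscrews force $E$ to be UR. Azzam \cite{Azz21}, building on Aikawa and Hirata \cite{AH08}, proved that $A_\infty$ is equivalent to semi-uniformity together with UR. Azzam, Hofmann, Martell, Mourgoglou and Tolsa \cite{AHMMT20} proved that, given corkscrews, weak-$A_\infty$ is equivalent to UR together with the weak local John condition. See \cite{CJ26} for a recent reformulation of that condition.

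Our first result says that the connectivity statements in these theorems do not depend on the operator.

\begin{main}\label{thmi}
Let $E$ be ADR and let $L$ be any operator as above.
\begin{enumerate}
\item $\omega_L$ is doubling if and only if $\Omega$ is semi-uniform.
\item If $E$ is UR and $\omega_L$ is weak-$A_\infty$, then $\Omega$ satisfies the weak local John condition.
\end{enumerate}
\end{main}

The proof of (2) for the Laplacian in \cite{AHMMT20} relies on the Alt--Caffarelli--Friedman formula. Ours is a short argument with the maximum principle.

Rectifiability does require some hypothesis on $A$: David and Mayboroda \cite{DM21} built an operator whose elliptic measure on the four-corner Cantor set is comparable to $\sigma$. Call a measure $\fm$ on $\Omega$ {\bf Carleson} if $\fm(B)\lec r_B^d$ for $B$ centered on $E$ with $r_B<\diam E$. We say $L$ is a {\bf Dahlberg--Kenig--Pipher (DKP) operator} if $A$ is locally Lipschitz, $\delta|\nabla A|$ is bounded, and
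\[
\delta\,|\nabla A|^2\,dx\quad\text{is a Carleson measure.}
\]
Kenig and Pipher \cite{KP01} proved the $A_\infty$ property for these operators in Lipschitz domains.

There are two kinds of converse in the literature. Hofmann, Martell, Mayboroda, Toro and Zhao \cite{HMMTZ21} treat all DKP operators, but assume that $\Omega$ is uniform. Their proof produces exterior corkscrews, which need not exist in a semi-uniform domain. Azzam, Garnett, Mourgoglou and Tolsa \cite{AGMT23} and Cao, Hidalgo-Palencia and Martell \cite{CHM24} need no connectivity, but assume a Carleson condition on the first power $|\nabla A|\,dx$, or variants and perturbations of it. That condition makes $A$ converge at almost every boundary point, whereas a DKP matrix may keep wandering through the elliptic matrices.

Our second result removes both restrictions. It uses only the mean oscillation
\[
\alpha_A(x)=\inf_{A_0\text{ constant}}\Big(\fint_{B(x,\delta(x)/2)}|A-A_0|^2\Big)^{1/2},
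\]
in the spirit of \cite{DLM22}.

\begin{main}\label{thmii}
Suppose $\Omega$ has corkscrews, $E$ is ADR, and $\alpha_A^2\,dx/\delta$ is a Carleson measure. If $\omega_L$ is weak-$A_\infty$, or merely has a corona decomposition (Definition \ref{d:corona}), then $E$ is UR.
\end{main}

By \cite[Theorem 1.1]{CHM24}, the conclusion therefore also holds if the bounded solutions of $L$ satisfy Carleson measure estimates. Combining the two theorems gives our main result.

\begin{main}\label{thmiii}
Let $\Omega\subseteq\R^{d+1}$, $d\ge2$, have ADR boundary, and let $L$ be a DKP operator.
\begin{enumerate}
\item $\omega_L$ is $A_\infty$ if and only if $\Omega$ is semi-uniform and $E$ is UR.
\item If $\Omega$ has corkscrews, then $\omega_L$ is weak-$A_\infty$ if and only if $E$ is UR and $\Omega$ satisfies the weak local John condition.
\end{enumerate}
In each case the property holds for one DKP operator if and only if it holds for all of them.
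\end{main}

In the appendix we show that the exponent $2$ is the largest possible in Theorem \ref{thmii} and Theorem \ref{thmiii}(2).

\begin{prop}\label{p:example}
There are an ADR set $E\subseteq\R^{d+1}$ that is not UR and a smooth symmetric elliptic matrix $A$ on $\Omega=E^c$ such that $\omega_L$ is weak-$A_\infty$, the function $|A-I|+\delta|\nabla A|$ is bounded, and $(|A-I|+\delta|\nabla A|)^p\,dx/\delta$ is Carleson for every $p>2$.
\end{prop}

We make no claim of sharpness for Theorem \ref{thmiii}(1), and we do not treat the plane.

As in \cite{HLMN17}, which develops ideas of Lewis and Vogel \cite{LV07}, we prove Theorem \ref{thmii} by showing that the Green function $u$ is close to affine at most places and scales. Their integration by parts with $|\nabla u|^2$ leaves an error that is linear in $\nabla A$. We work instead with the flux density
\[
\Theta=A\nabla u\cdot\nabla u/|\nabla u|,
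\]
for which the linear errors cancel. However, $\Theta$ is not a convex function of $\nabla u$, so it behaves like a subsolution only where $u$ is already flat. To pass through the places where flatness is lost, we show that near such a place either $\Theta$ has dropped, or there is a new flat point at which $\Theta$ is larger by a definite factor. Since $\Theta$ is bounded, the second alternative can recur only boundedly often. This step borrows the linearization of viscosity solutions from De Silva \cite{DeS11}. We freeze coefficients by compactness, as in \cite{HMMTZ21}.

\section{Preliminaries}

\subsection{Notation and cubes}

Set $n=d+1$ and write $x=(x',x_n)$, $B_r=B(0,r)$ and $B_r^+=B_r\cap\{x_n>0\}$. Constants in $\lec$ and $\sim$ depend only on the constants in the hypotheses, unless we say otherwise. By ADR, for $B$ centered on $E$ and $0<t<1$,
\begin{equation}\label{thin}
|\{x\in B:\delta(x)<tr_B\}|\lec t\,r_B^{n}.
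\end{equation}

Let $\cD$ be the dyadic cubes on $E$ \cite{DS93}. A cube $Q$ has side $\ell(Q)=2^{-k}\lec\diam E$, measure $\sigma(Q)\sim\ell(Q)^d$ and center $\zeta_Q$, and it lies in $B_Q=B(\zeta_Q,C\ell(Q))$. For a large constant $C_1$, the open sets
\[
U_Q=\{x\in\Omega\cap C_1B_Q:\delta(x)>\ell(Q)/C_1\}
\]
cover $\{x\in\Omega:\delta(x)\le\diam E\}$.

A family of cubes is {\it Carleson} if its members inside any $R\in\cD$ have total measure $\lec\sigma(R)$. A {\it tree} $S$ is a family of subcubes of a top cube $Q(S)$ that contains, with each of its cubes $Q$, all cubes between $Q$ and $Q(S)$. A {\it corona decomposition} is a partition of $\cD$ into a Carleson family and trees whose tops form a Carleson family.

Cubes $P,Q$ are {\it $H$-close} if $H^{-1}\le\ell(P)/\ell(Q)\le H$ and $\dist(P,Q)\le H(\ell(P)+\ell(Q))$. Call $Q$ {\it $H$-interior} if it lies in a tree $S$ containing every cube $H$-close to $Q$, and $H\ell(Q)\le\ell(Q(S))$. For each $H$,
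\begin{equation}\label{interior}
\text{the cubes that are not $H$-interior form a Carleson family;}
\end{equation}
see \cite[Lemma I.3.26]{DS93} and \cite[Lemma 2.5]{CHM24}.

\subsection{Uniform rectifiability}

\begin{lemma}[{\cite[Lemma 2.2]{HMM16}}]\label{l:HMM}
If $E$ is UR and $\eta>0$, there is a corona decomposition with the following property. Each tree $S$ has an $\eta$-Lipschitz graph $\Gamma_S$ such that, for $Q\in S$, every point of $E\cap\eta^{-1}B_Q$ is within $\eta\ell(Q)$ of $\Gamma_S$, and every point of $\Gamma_S\cap\eta^{-1}B_Q$ is within $\eta\ell(Q)$ of $E$.
\end{lemma}

Say $Q$ has an {\it $(\ve_*,K_0)$-half-space} if there is a half-space $\Pi$ such that, with $B=B(\zeta_Q,\ve_*^{-2}\ell(Q))$,
\[
\Pi\cap B\cap E=\emptyset,\qquad \delta\le\ve_*\ell(Q)\text{ on }\p\Pi\cap B,\qquad\dist(Q,\p\Pi)\le K_0^{3/2}\ell(Q).
\]

\begin{lemma}[{\cite[Proposition 1.17]{HLMN17}}]\label{l:WHSA}
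Suppose that, for some $K_0$ and every small $\ve_*$, the cubes with no $(\ve_*,K_0)$-half-space form a Carleson family. Then $E$ is UR.
\end{lemma}

\subsection{Background on elliptic measure}

The Green function $G(x,\cdot)$ solves the adjoint equation away from $x$, and $G(x,y)\lec|x-y|^{1-d}$. We extend it by zero outside $\Omega$. We use the following standard estimates; see \cite{HKM} and \cite[Section 2]{CHM24}. Let $B$ be centered on $E$ with $r=r_B\lec\diam E$. Then
\begin{equation}\label{bourgain}
\omega^x(2B)\gec1\quad\text{for }x\in\Omega\cap B.
\end{equation}
There is $\mu>0$ such that every solution $u\geq0$ in $\Omega\cap2B$ vanishing on $E\cap2B$ satisfies
\begin{equation}\label{holder}
u(x)\lec(\delta(x)/r)^{\mu}\sup_{\Omega\cap2B}u\quad\text{for }x\in\Omega\cap B.
\end{equation}
Finally, for $x\in\Omega\setminus4B$,
\begin{equation}\label{green}
r^{d-1}\sup_BG(x,\cdot)\lec\omega^x(4B),\qquad\omega^x(B)\lec r^{d-1}\sup_{2B}G(x,\cdot).
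\end{equation}

\begin{lemma}[{\cite{BL04}, \cite[Section 3]{HL18}}]\label{l:BL}
Let $\Delta_x=E\cap B(\hat x,10\delta(x))$, where $\hat x\in E$ is nearest to $x$. Suppose there is $c>0$ such that $\omega^x(F)\geq c$ whenever $\delta(x)<\diam E$, $F\subseteq\Delta_x$ and $\sigma(F)\geq(1-c)\sigma(\Delta_x)$. Then $\omega_L$ is weak-$A_\infty$.
\end{lemma}

\begin{definition}\label{d:corona}
We say $\omega_L$ {\bf has a corona decomposition} if there is a corona decomposition of $\cD$ and, for each tree $S$, a pole $x_S$ and a number $t_S>0$ such that $\delta(x_S)\gec\ell(Q(S))$ and $\omega^{x_S}(Q)\sim t_S\sigma(Q)$ for all $Q\in S$.
\end{definition}

This asks slightly less than the definition in \cite{CHM24}. It holds whenever $\Omega$ has corkscrews and $\omega_L$ is weak-$A_\infty$ \cite[Theorem 1.9(i)]{CHM24}.

\section{Proof of Theorem \ref{thmi}}

\subsection{Doubling}

Suppose $\Omega$ is semi-uniform. Let $B=B(\xi,r)$ with $\xi\in E$ and $r\le\diam E$, and let $M_0$ be large. Given $y\in\Omega\cap8B$, follow a cigar from $y$ to $\xi$ until it enters $\frac14B$. This gives a Harnack chain in $\frac14M_0B$ of length $\lec1+\log(8r/\delta(y))$. If $x\notin\frac12M_0B$, then \eqref{green} yields, for some $N$,
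\[
G(x,y)\lec(r/\delta(y))^Nr^{1-d}\omega^x(B).
\]
Apply Moser's estimate for subsolutions with exponent $1/(2N)$ and use \eqref{thin}. We get $\sup_{4B}G(x,\cdot)\lec r^{1-d}\omega^x(B)$, so $\omega^x(2B)\lec\omega^x(B)$ by \eqref{green}. If instead $x\in\frac12M_0B$ is as in \eqref{doubling}, then $\delta(x)\geq\min\{a,1\}r$. A chain of the same kind and \eqref{bourgain} then give $\omega^x(B)\geq c(a)$. Thus $\omega_L$ is doubling.

For the converse we use the following lemma. The point is that $c_1$ does not depend on $K$.

\begin{lemma}\label{l:step}
Assume \eqref{doubling}. There is $c_1>0$ such that the following holds for every $K$. Let $x\in\Omega$ and $\xi\in E$ satisfy
\[
|x-\xi|\le K\delta(x),\qquad \delta(x)/K\le r:=\min\{|x-\xi|,\diam E\}/(100M_0).
\]
Then a Harnack chain of length $C(K)$ joins $x$ to a point $y$ with $|y-\xi|\le2r$ and $\delta(y)\geq c_1r$.
\end{lemma}

\begin{proof}
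Let $B=B(\xi,r)$. By \eqref{doubling} and \eqref{bourgain}, $\omega^x(B)\geq c(K)$. Let $y$ maximize $G(x,\cdot)$ on $\overline{2B}$. By \eqref{green}, and \eqref{doubling} with $a=1$,
\[
G(x,y)\gec r^{1-d}\omega^x(B)\gec r^{1-d}\omega^x(16B)\gec\sup_{4B}G(x,\cdot).
\]
Hence \eqref{holder} gives $\delta(y)\geq c_1r$. Also $G(x,y)\geq c(K)\delta(x)^{1-d}$. The set $\{G(x,\cdot)>G(x,y)/2\}$ lies in $B(x,C(K)\delta(x))$ by the pointwise bound on $G$, and it is connected by the maximum principle. On it $\delta\geq c(K)\delta(x)$, by \eqref{holder}. Covering it by balls gives the chain.
\end{proof}

Let $x\in\Omega$ and $\xi\in E$. After moving $x$ straight towards a nearest boundary point, we may assume $\delta(x)\le\diam E$. Put $t=|x-\xi|$ and $R=200M_0/c_1$. If $\delta(x)\le ct$ with $c$ small, ADR provides $\zeta\in E$ with $R\delta(x)\le|x-\zeta|\lec R\delta(x)$ and $|x-\zeta|\le\diam E$. Lemma \ref{l:step} at $\zeta$ then leads to a point where $\delta$ is at least $2\delta(x)$. Repeat this until reaching a point $x'$ with $\delta(x')>ct$. Then $\delta(x')\sim t$ and $|x'-x|\lec t$.

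Now apply Lemma \ref{l:step} repeatedly at $\xi$, starting from $x'$. One value of $K$ serves for all steps. The balls of the resulting chain first grow and then shrink geometrically, and the largest has size $\sim t$. Joining their centers gives a cigar from $x$ to $\xi$. This proves part (1).

\subsection{The weak local John condition}

\begin{lemma}\label{l:T}
If $E$ is UR, there is a relatively closed set $\cT\subseteq\Omega$ with the following properties.
\begin{enumerate}
\item Two points in the same component of $\Omega\setminus\cT$ are joined by a $C$-cigar in $\Omega$.
\item $\cT$ is covered by closed balls $b_i=\overline B(x_i,\delta(x_i)/100)$, locally finite in $\Omega$, with $\sum_{x_i\in B}\delta(x_i)^d\lec r_B^d$ for all $B$ centered on $E$ with $r_B<\diam E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:HMM} with $\eta$ small in terms of $C_1$. Choose $H$ so that $P$ and $Q$ are $H$-close whenever $U_P\cap U_Q\neq\emptyset$. Let $\cT$ be the relative closure of the set of points that lie in no $U_Q$, or lie in $U_Q$ for some $Q$ that is not $H$-interior. Then (2) follows from \eqref{interior}.

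Let $V$ be a component of $\Omega\setminus\cT$. All cubes $Q$ with $U_Q\cap V\ne\emptyset$ belong to one tree $S$, and $\dist(\cdot,\Gamma_S)\sim\delta$ on $V$. So $V$ lies on one side of $\Gamma_S$, say above it. Let $e$ be the upward direction. For $x,y\in V$ put $t=2|x-y|\lec\ell(Q(S))$, and consider the polygonal path with vertices $x,\,x+te,\,y+te,\,y$.

A point $w$ of the first two segments has height $h\sim\delta(x)+|w-x|$ above $\Gamma_S$. If $x\in U_Q$, then $Q$ has an ancestor in $S$ of side $\sim h$. Lemma \ref{l:HMM} for this ancestor gives $\delta(w)\gec h$. The last segment is treated in the same way, so the path is a cigar.
\end{proof}

The idea of the proof of part (2) is that a diffusion visits few of the balls $b_i$, and is unlikely to travel far from any ball it has visited.

Fix $x_0\in\Omega$ and rescale so that $\delta(x_0)=1$. We will choose large constants $R,M,K,N$ in this order. By first moving $x_0$ towards a nearest boundary point, we may assume that $\diam E$ is much larger than $KR$. We may also add $x_0$ to $\cT$, and one ball to the cover.

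For $x\in\cT$, let $D_x$ be the component containing $x$ of
\[
\big(B(x,\delta(x)/2)\cup(\Omega\setminus\cT)\big)\cap B(x,K\delta(x)).
\]
By Lemma \ref{l:T}(1), there is a $C(K)$-carrot to $x$ from each point of $\overline{D_x}$. Put $Z_0=\{x_0\}$ and $Z_{j+1}=\bigcup_{x\in Z_j}\p D_x\cap\cT$. A concatenation of two carrots is a carrot, with a larger constant. So for some $C'=C'(K,N)$, the compact set $F$ of points of $E$ having a $C'$-carrot to $x_0$ contains $\p D_x\cap E$ for all $x\in Z_j$, $j\le N$.

It suffices to show that $\omega^{x_0}(F)\geq1/2$. Indeed, $F\subseteq\overline B(x_0,C')$, so covering $F$ by balls of radius $1/4$ and using \eqref{weak} then gives $\sigma(F)\geq c$. Take $\varphi\in C_c(E)$ with $1_F\le\varphi\le1$ and set $f(x)=1-\int\varphi\,d\omega^x$. We must show $f(x_0)\le1/2$.

Consider only the balls $b_i$ with $x_i\in B(x_0,2R)$, and let $\Delta_i=\Delta_{x_i}$ be as in Lemma \ref{l:BL}. Call $b_i$ {\it heavy} if $\omega^{x_0}(\Delta_i)>M\sigma(\Delta_i)$, and {\it light} otherwise. By Vitali's lemma, the union $O$ of the $\Delta_i$ over heavy balls has $\sigma(O)\lec1/M$. So $\omega^{x_0}(O)\le C(R)M^{-\vartheta}$ by \eqref{weak}.

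For a relatively closed $X\subseteq\Omega$, let $v_X$ be the least nonnegative $L$-supersolution in $\Omega$ that is at least $1$ on $X$. By \eqref{bourgain}, for a suitable $C$ the supersolution
\[
w(x)=v_{\Omega\setminus B(x_0,R)}(x)+C\omega^x(O)
\]
is at least $1$ outside $B(x_0,R)$ and on the heavy balls. Using \eqref{holder}, choose $R$ and then $M$ so that $w(x_0)\le1/4$.

Let $v_i=v_{b_i}$. Then $v_i(x)\lec\omega^x(\Delta_i)$ by \eqref{bourgain}. Also $v_i\le1-c_2$ outside $2b_i$ for some $c_2>0$, by \eqref{holder}, Harnack's inequality for $1-v_i$, and the maximum principle. The sum $v$ of the $v_i$ over light balls is a supersolution, and $v(x_0)\lec MR^d$ by Lemma \ref{l:T}(2).

We claim that, with $a=(CK^{-\mu}+N^{-1})/c_2$,
\begin{equation}\label{markov}
f\le j/N+av+w\quad\text{on }Z_j,\qquad0\le j\le N.
\end{equation}
This is trivial for $j=N$. Assume it for $j+1$, and let $x\in Z_j$. We may suppose $w(x)<1$, so that $x$ lies in $B(x_0,R)$ and in a light ball $b_i$. Let $v_*=v_{\Omega\setminus B(x,K\delta(x))}$. Then on $\p D_x$,
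\[
f\le v_*+\frac{j+1}N+a(v-v_i)+a(1-c_2)+w.
\]
Indeed, $f$ vanishes continuously on $\p D_x\cap E$, and $v_*=1$ on the outer sphere. All other points of $\p D_x$ lie in $Z_{j+1}\setminus2b_i$. The right side is a nonnegative supersolution, so the inequality holds at $x$. There $v_i(x)=1$, and $v_*(x)\le CK^{-\mu}$ by \eqref{holder}. This proves \eqref{markov}.

Taking $j=0$ and $K,N$ large gives $f(x_0)\le1/2$, and Theorem \ref{thmi} follows.

\section{Proof of Theorem \ref{thmii}: Part I}

This section studies flat points. For an elliptic matrix $A$ and $p\neq0$, let
\[
\Theta(A,p)=\frac{Ap\cdot p}{|p|},\qquad b(A,p)=\nabla_p\Theta(A,p).
\]
Then $|p|/\Lambda\le\Theta\le\Lambda|p|$, and by homogeneity
\begin{equation}\label{euler}
b(A,p)\cdot p=\Theta(A,p).
\end{equation}

Let $u\geq0$ be continuous on $\R^n$ and smooth near a point $x$ with $u(x)>0$ and $\nabla u(x)\ne0$. Define
\begin{gather*}
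\Theta(x)=\Theta(A(x),\nabla u(x)),\qquad\rho(x)=\frac{u(x)}{|\nabla u(x)|},\qquad T_x(y)=u(x)+\nabla u(x)\cdot(y-x),\\
\beta(x)=\sup_{B(x,4\rho(x))}\frac{T_x-u}{u(x)},\qquad\cC_K(x)=\{y:|y-x|\le K\rho(x),\ T_x(y)\geq u(x)/K\}.
\end{gather*}
The flatness $\beta$ is one-sided, since we know nothing about $u$ behind the plane $\{T_x=0\}$. A {\it gradient line} is an integral curve of $\nabla u/|\nabla u|^2$; we parametrize it by the value of $u$. The rescaling $u(x+r\,\cdot)/r$ leaves $\Theta$ and $\beta$ unchanged.

\subsection{Constant coefficients}

A {\it model solution} is a Lipschitz function $v\geq0$ on $\R^n$ such that $U=\{v>0\}$ is connected, $\emptyset\neq U\ne\R^n$, and $\dv A_0\nabla v=0$ in $U$ for a constant elliptic matrix $A_0$. A smooth function $\phi$ {\it touches} $v$ at $\xi\in\p U$ if $\phi\le v$ near $\xi$, $\phi(\xi)=0$ and $\nabla\phi(\xi)\neq0$. The first lemma is a form of Caffarelli's expansion at a point with a tangent ball \cite[Lemma 11.17]{CS05}.

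\begin{lemma}\label{l:touch}
If $\phi$ touches a model solution at $\xi$, there are $y_k\in U$ with $y_k\to\xi$, $\beta(y_k)\to0$ and $\lim\Theta(y_k)\geq\Theta(A_0,\nabla\phi(\xi))$.
\end{lemma}

\begin{proof}
Let $\xi=0$ and $\nu=\nabla\phi(0)/|\nabla\phi(0)|$. We claim that, as $t\downarrow0$, $v(ty)/t$ converges to a multiple $a\,y\cdot\nu$ locally uniformly in $\{y\cdot\nu>0\}$. For this we may change variables linearly and assume $v$ is harmonic.

The set $U$ contains a ball $B$ tangent to $\{\phi=0\}$ at $0$. By the Poisson formula, $v(y)/\dist(y,\p B)$ equals $\int_{\p B}v(\zeta)|y-\zeta|^{-n}$ times a factor with a positive limit as $y\to0$. Since $v$ is Lipschitz, Fatou's lemma gives $\int_{\p B}v(\zeta)|\zeta|^{-n}<\infty$. The claim follows by dominated convergence.

The gradients converge as well, and $a\geq|\nabla\phi(0)|$ because $v\geq\phi$. As $v\geq0$ everywhere, $y_k=\nu/k$ has the required properties.
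\end{proof}

We next consider the linearized problem. Let $w\geq-1$ solve $\dv A_0\nabla w=0$ in $B_3^+$, with $w(e_n)=0$. Let $b=b(A_0,e_n)$, so that $b\cdot e_n\sim|b|\sim1$, and let $|\gamma|\lec1$. Consider sets $Z=\Gamma\cap\{0\le x_n\le h\}$, where $\Gamma\subseteq B_3$ is a closed solid ellipsoid and $h>0$. A {\it barrier on $Z$} is a smooth function $\phi$ on $\R^n$ such that
\begin{gather*}
\dv A_0\nabla\phi\geq0\text{ in }Z,\qquad\p_b\phi\geq\gamma\text{ on }Z\cap\{x_n=0\},\\
\phi\le w\text{ on }Z\cap\{x_n=h\},\qquad\phi\le-1\text{ on }Z\cap\p\Gamma.
\end{gather*}

\begin{lemma}\label{l:linear}
Suppose every barrier satisfies $\phi\le w$ on $Z\cap\{x_n>0\}$. Then, for some $c>0$,
\[
\gamma-\p_bw=P+R\quad\text{in }B_c^+,
\]
where $P$ is the Poisson integral for $A_0$ in $\{x_n>0\}$ of a finite positive measure, $|R|\lec x_n$, and $|\nabla^2R|\lec1$.
\end{lemma}

\begin{proof}
Make a linear change of variables preserving the half-space, and multiply $b$ and $\gamma$ by a positive constant. We may then assume that $w$ is harmonic in $B_3^+$, $w(e_n)\lec1$, and $b=(b',1)$. Put $W=w+2-\gamma x_n$ and $g=\gamma-\p_bw=-\p_bW$. Since $w+1$ is nonnegative and harmonic, $\int_{|x'|<2}|W(x',h)|\,dx'\lec1$ for $0<h<2$.

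For small $h$, let $f=\chi W(\cdot,h)\geq0$, where $0\le\chi\le1$ is smooth, supported in $\{|x'|<2\}$ and equal to $1$ on $\{|x'|\le3/2\}$. Let $W_h$ be the harmonic function in the strip $\{0<x_n<h\}$ with Fourier transform
\[
\widehat{W_h}(\xi,t)=\frac{m(\xi,t)}{m(\xi,h)}\hat f(\xi),\qquad m(\xi,t)=\cosh t|\xi|-i\,b'\cdot\xi\,\frac{\sinh t|\xi|}{|\xi|}.
\]
It is smooth on the closed strip, equals $f$ on the top, and has $\p_bW_h=0$ on the bottom.

For $h=1$ the multiplier is a smooth symbol of order zero, uniformly in $0\le t\le1$. So its kernel is $O(|x'|^{-d-1})$ for $|x'|\geq1$. By scaling, $|W_h|\lec h$ where the strip meets $\p B_{5/2}$. Hence a smooth extension of $W_h-2+\gamma x_n$ is a barrier with $\Gamma=\overline{B_{5/2}}$, and $W\geq W_h$. Equality holds on the top for $|x'|\le3/2$, so there
\begin{equation}\label{topsign}
g+\p_bW_h\geq0.
\end{equation}
The multiplier taking $f$ to $\p_bW_h(\cdot,h)$ is
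\[
\frac{(|\xi|^2+(b'\cdot\xi)^2)\sinh h|\xi|}{|\xi|\,m(\xi,h)}=O(h|\xi|^2).
\]
As $\|f\|_1\lec1$, it follows that $\p_bW_h(\cdot,h)\to0$ in distributions as $h\to0$.

Take $0\le\zeta\in C_c^\infty(B_{3/2})$ with $\zeta=1$ on $B_{5/4}$. Let $G_h$ and $P_h$ be the Green function and Poisson kernel of $\{x_n>h\}$. For $x\in B_1$ with $x_n>h$, Green's formula gives
\[
g(x)=\int P_h(x,y')(\zeta g)(y',h)\,dy'+\int_{y_n>h}g\,\big(G_h(x,\cdot)\Delta\zeta+2\nabla G_h(x,\cdot)\cdot\nabla\zeta\big).
\]
In the last integral write $g=-\p_bW$ and integrate by parts. The $L^1$ bounds on $W$ show that it is bounded in $C^3$ as a function of $x$, uniformly in $h$. It vanishes when $x_n=h$.

By \eqref{topsign}, the first integral is the Poisson integral of a positive measure, up to an error tending to zero at each $x$. These measures have bounded mass, as one sees by evaluating at $e_n/2$. Let $h\to0$ along a subsequence.
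\end{proof}

The next lemma bounds the loss of flatness by the deficit of $\Theta$ from its boundary values.

\begin{lemma}\label{l:gain}
For each $K\geq2$ there is $C_K\geq1$ such that for each $\tau>0$ there are $\theta,\ve_0\in(0,1/4)$ with the following property. Let $v$ be a model solution and $x\in U$, with $\beta(x)\le\ve\le\ve_0$, $1/2\le\lambda\le2$ and $|\Theta(x)-\lambda|\le2\ve$. Suppose that
\begin{equation}\label{super}
\Theta(A_0,\nabla\phi(\xi))\le\lambda\quad\text{whenever $\phi$ touches $v$ at }\xi\in\p U\cap B(x,4\rho(x)).
\end{equation}
Let $z$ be the point on the gradient line through $x$ with $v(z)=\theta v(x)$. Then $\cC_K(z)\subseteq U$, and
\begin{equation}\label{gain}
\beta(z)+|\lambda-\Theta(z)|\le C_K(\lambda-\Theta(y))+\tau\ve\quad\text{for all }y\in\cC_K(z).
\end{equation}
\end{lemma}

\begin{proof}
Fix $\theta\ll1/K$ and take any sequence of data with $\ve_k\to0$. It suffices to prove \eqref{gain} along a subsequence, with $C_K'\theta+o(1)$ in place of $\tau$ and with $C_K,C_K'$ independent of $\theta$.

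Choose coordinates in which $x=e_n$ and $T_x(y)=q_ky_n$, where $q_k\sim1$. The functions
\[
w_k(y)=\frac{v_k(y)-q_ky_n}{q_k\ve_k}
\]
vanish at $e_n$ and satisfy $w_k\geq\max\{-1,-y_n/\ve_k\}$ in $B_3$. By Harnack's inequality we may assume $w_k\to w$ smoothly on compact subsets of $B_3^+$. We may also assume that the matrices $A_k$ converge to $A_0$, and that $(\lambda_k-\Theta_k(e_n))/(q_k\ve_k)\to\gamma$, where $|\gamma|\lec1$. Then $z_k\to z=\theta e_n$, $\rho(z_k)\to\theta$, and
\begin{equation}\label{lin}
\frac{\lambda_k-\Theta_k}{q_k\ve_k}\to\gamma-\p_bw\quad\text{locally uniformly in }B_3^+.
\end{equation}

{\bf Claim:} every barrier $\phi$ satisfies $w_k\geq\phi-o(1)$ uniformly on $\Gamma\cap\{y_n\le h\}$.

Adding a small multiple of $y_n+y_n^2-20$ to $\phi$, we may assume that its four defining inequalities are strict. Suppose that, for infinitely many $k$, the minimum $\mu_k$ of $w_k-\phi$ on this set is negative, and is attained at $\xi_k\to\xi$. Since $w_k\geq-y_n/\ve_k$, we have $\xi\in Z$. The strict inequalities keep $\xi$ off $\p\Gamma$ and off $\{y_n=h\}$. So
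\[
\phi_k=q_k\big(y_n+\ve_k(\phi+\mu_k)\big)
\]
lies below $v_k$ near $\xi_k$, with equality at $\xi_k$. There $\nabla\phi_k\neq0$ and $\dv A_k\nabla\phi_k>0$, which forces $\xi_k\in\p U_k$. In particular $\xi_n=0$. Now \eqref{super} gives
\[
\lambda_k\geq\Theta_k(e_n)+q_k\ve_k(\p_b\phi(\xi)+o(1)).
\]
Thus $\p_b\phi(\xi)\le\gamma$, a contradiction. This proves the claim.

So Lemma \ref{l:linear} applies. Let $\nu$ be the measure representing $P$, and put $m=\theta+P(z)$. Let $|y|\lec\theta$ and $y_n\geq\theta$. Integrate $\p_b\nabla^2w=-\nabla^2(P+R)$ from $y$ in the direction $b$, over a fixed small length. This gives
\[
|\nabla^2w(y)|\lec1+\int\!\!\int_0^\infty\frac{dt\,d\nu(\zeta)}{(\theta+t+|\zeta|)^{d+2}}\lec1+\frac{P(z)}\theta=\frac m\theta.
\]
Hence $w\geq l-C\theta m$ at these points, where $l$ is the affine function tangent to $w$ at $z$. At all points with $|y|\lec\theta$ we have
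\[
\p_b(w-l)(y)=(P+R)(z)-(P+R)(y)\le Cm,
\]
because $P\geq0$. Integrating along $b$ up to height $\theta$, we conclude that $w\geq l-C\theta m$ on all of $B_{7\theta}^+$.

Let $\Gamma=\overline{B_{13\theta/2}}$. Choose a smooth $\zeta\geq0$ that vanishes on $B_{6\theta}$ and is sufficiently large on $\p\Gamma$. For small $h$,
\[
l-C\theta m-\zeta+\theta^2\big(y_n/h+(y_n/h)^2-2\big)
\]
is a barrier. By the claim, and by uniform convergence on $\{y_n\geq h\}$, we get $w_k\geq l-C\theta m-o(1)$ on the whole ball $B_{6\theta}$. This ball contains $B(z_k,4\rho(z_k))$. Together with \eqref{lin}, this shows
\[
\beta(z_k)+|\lambda_k-\Theta_k(z_k)|\lec(P(z)+\theta+o(1))\ve_k.
\]

Finally, suppose $y_k\in\cC_K(z_k)$ converge to $y$. Then $|y-z|\le K\theta$ and $y_n\geq\theta/K$. So $y_k\in U_k$ for large $k$, and $P(z)\le C(K)P(y)$ by Harnack's inequality. By \eqref{lin},
\[
\lambda_k-\Theta_k(y_k)\geq(cP(y)-CK\theta-o(1))\ve_k.
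\]
The last three estimates give the result.
\end{proof}

\subsection{Slowly varying coefficients}

From here to the end of Section \ref{s:II}, $A$ is smooth in $\Omega$. The function $u\geq0$ is continuous on $\R^n$, smooth in $\Omega$ and zero outside $\Omega$. It need not be an exact solution, and we put $g=\dv A\nabla u$. Fix $M\geq1$; implicit constants may depend on it. Let
\[
W_\eta(x)=\{y\in\Omega\cap B(x,\delta(x)/\eta):\delta(y)>\eta\delta(x)\}.
\]
Call $x\in\Omega$ {\it $\eta$-regular} if
\begin{align}
&u\le M(\delta+\eta\delta(x))&&\text{on }B(x,\delta(x)/\eta),\label{R1}\\
&\delta^k|\nabla^ku|\le Mu\ \ (k\le3),\qquad\delta|\nabla A|+\delta|g|\le\eta&&\text{on }W_\eta(x).\label{R2}
\end{align}
At such a point $\Theta\le2\Lambda M^2$. If also $\Theta(x)\geq1/2$, then $u(x)\sim\rho(x)\sim\delta(x)$.

\begin{lemma}\label{l:compact}
Suppose $0$ is $\eta_k$-regular for $(\Omega_k,A_k,u_k)$, with $\eta_k\to0$, $\delta_k(0)=1$ and $\inf u_k(0)>0$. Then, along a subsequence, there is a model solution $v$ with $0\in U$ such that $A_k\to A_0$, $\delta_k\to\dist(\cdot,\p U)$, and $u_k\to v$ in $C^2$, on compact subsets of $U$.

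If $y_k\to y\in U$ and $\nabla v(y)\neq0$, then $\limsup\beta_k(y_k)\le\beta(y)$. If moreover $\beta_k(y_k)\le\ve<1$ for large $k$, then $\beta(y)\le\ve$.
\end{lemma}

\begin{proof}
We may assume that $\p\Omega_k$ converges locally to a closed set $E_\infty$. Let $U$ be the component of $E_\infty^c$ containing $0$. The convergence in $U$ and the limit equation follow from \eqref{R1} and \eqref{R2}. The limit $v$ is positive in $U$, with $v\le M\dist(\cdot,\p U)$ and $|\nabla v|\le M^2$. Extend it by zero.

Then $u_k\geq v-o(1)$ locally uniformly in $\R^n$, which gives the first statement on $\beta$. For the second, note that $\liminf u_k\geq T_y-\ve v(y)>0$ on the convex set $\{T_y>\ve v(y)\}\cap B(y,4\rho(y))$. By \eqref{R1} this set misses $E_\infty$, so it lies in $U$, and $T_y-v\le\ve v(y)$ on it. In the rest of the ball this inequality is trivial.
\end{proof}

\begin{lemma}\label{l:flat}
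Let $x$ be $\eta$-regular.
\begin{enumerate}
\item Let $K,\tau>0$. If $\Theta(x)\geq1/2$, and $\beta(x)$ and $\eta$ are small in terms of $K$ and $\tau$, then $\cC_K(x)\subseteq\Omega$, and on $\cC_K(x)$,
\[
\frac{|u-T_x|}{u(x)}+|\nabla u-\nabla u(x)|+\delta|\nabla^2u|+|A-A(x)|+\beta+\Big|\frac\delta{\rho(x)}-\frac{T_x}{u(x)}\Big|\le\tau.
\]
\item If $\Theta(x)\geq1/2$, $\beta(x)\le\ve\le1/2$, and $\eta$ is small in terms of $\ve$, then $\delta(x)|\nabla^2u(x)|\lec\ve$.
\item There is $C_2=C_2(d,\Lambda)$ with the following property. If $u(x)\geq C_2\delta(x)$ and $\eta$ is small in terms of $\ve'$, then some $x'\in W_\eta(x)\cap B(x,2\delta(x))$ has $\beta(x')<\ve'$ and $\Theta(x')>1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case apply Lemma \ref{l:compact} to a sequence of counterexamples.

In (1) the limit has $\beta(0)=0$. So $v=T_0$ near $0$ by the strong maximum principle, and in all of $U$ by analyticity. Since $v$ vanishes on $\p U$, we get $U=\{T_0>0\}$. Every term in the sum therefore tends to zero.

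In (2), $v-T_0+\ve v(0)$ is a nonnegative solution in $B(0,\rho(0)/2)$ with value $\ve v(0)$ at $0$. Hence $|\nabla^2v(0)|\lec\ve$.

In (3), $B_1\subseteq U$, and Hopf's lemma gives $v\geq\phi:=cv(0)(1-|y|^2)$ with $c=c(d,\Lambda)$. This $\phi$ touches $v$ at a point of $\p B_1\cap\p U$. If $C_2$ is large, Lemma \ref{l:touch} gives a point of $U\cap B_2$ with $\beta<\ve'$ and $\Theta>1$. That point serves as $x'$ for large $k$.
\end{proof}

\begin{lemma}\label{l:dichotomy}
Given $K$, take $C_K,\theta,\ve_0$ from Lemma \ref{l:gain} with $\tau=1/(8C_K)$. Let $\ve\le\ve_0$, $s=\ve/(4C_K)$ and $\ve'>0$, and let $\eta$ be small in terms of these. Suppose $z$ is $\eta$-regular, and that
\begin{equation}\label{three}
\beta\le\ve,\qquad\Theta\geq1-\ve,\qquad\Theta\le1+s
\end{equation}
on the gradient line from $z$ up to the level $u(z)/\theta$. Suppose one of these inequalities is an equality at $z$. Then at least one of the following holds.
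\begin{itemize}
\item[(down)] $\Theta<1-s$ on $\cC_K(z)$.
\item[(up)] Some $x'\in W_\eta(z)$ with $|x'-z|\lec u(z)/\theta$ has $\beta(x')<\ve'$ and $\Theta(x')>1+s/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Take counterexamples with $\eta_k\to0$ and apply Lemma \ref{l:compact} at $z$. The gradient lines have bounded speed, and they stay away from the boundary by \eqref{R1}. So they converge to a gradient line of $v$, from $z$ to a point $x$. On it \eqref{three} holds, with an equality at $z$.

Put $\lambda=1+s/2$. If \eqref{super} fails, Lemma \ref{l:touch} gives (up) for large $k$. Otherwise \eqref{gain} holds, with $\tau\ve=s/2$. Taking $y=z$ in it rules out $\Theta(z)=1+s$. Hence its left side is at least $\ve$, and $\lambda-\Theta\geq(\ve-s/2)/C_K\geq3s$ on $\cC_K(z)$. This gives (down) for large $k$.
\end{proof}

\section{Proof of Theorem \ref{thmii}: Part II}\label{s:II}

We keep the setting of the last subsection. Let $\cR$ be an open set whose closure is compact in $\Omega$ and consists of $\eta$-regular points with $\delta\le\diam E$. Let $f\in L^2(\cR)$ be a vector field with
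\[
\dv(A\nabla u+f)=0\quad\text{in }\cR.
\]
Put $\cR^*=\bigcup_{x\in\overline\cR}W_\eta(x)$, and let $\cE$ be the union of the balls $B(y,\delta(y)/2)$ over $y\in\cR^*\setminus\cR$. Define
\[
\fa=\delta|\nabla A|+\delta^2|\nabla^2A|+\delta|g|+\delta^2|\nabla g|+|f|,\qquad d\fm=(\fa^21_\cR+1_\cE)\,\frac{dx}\delta.
\]
In the application $\fm$ will be a Carleson measure.

Fix $C_3\geq1$, and let $K_0$ be large in terms of $C_3$. Given $\ve_*$, let $\cB$ be the family of cubes with no $(\ve_*,K_0)$-half-space. Set $C_0=50\Lambda^2$ and
\begin{gather*}
\cN(y,r)=\#\{P\in\cB:\ell(P)\le r,\ y\in C_3B_P\},\\
Y(x,N)=\{y\in\Omega\cap B(x,C_0\delta(x)):\cN(y,\delta(x))\le N\}.
\end{gather*}
Only boundedly many cubes of each generation are counted, and all of them have $\ell(P)\gec\delta(y)$. Constants in bounds for $\cN$ may depend on $C_3$. This section proves the following.

\begin{lemma}\label{l:main}
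For every $\ve_*>0$ there are $\ve',\eta,c>0$ and $N$, independent of $u$ and $\cR$, such that $\eta$ is admissible in Lemma \ref{l:flat}(3) and the following holds. If $x_0\in\cR^*$, $\beta(x_0)<\ve'$ and $\Theta(x_0)\geq1$, then
\begin{equation}\label{goal}
\fm(Y(x_0,N))\geq c\,\delta(x_0)^d.
\end{equation}
\end{lemma}

The parameters are chosen in the following order. First take $\kappa$ small, and $K$ large in terms of $\kappa$. Then take $C_K$ and $\theta$ from Lemma \ref{l:dichotomy}, and let $t_1$ be a small multiple of $\kappa\theta$. Next take $\ve$ small in terms of all these and of $\ve_*$, and put $s=\ve/(4C_K)$. Finally take $\ve'$, and then $\eta$, small.

We prove \eqref{goal} by induction on $k$, with constants $N_k$ and $c_k$, for those $x_0$ that also satisfy
\[
\Theta(x_0)\geq3\Lambda M^2(1+s/2)^{-k}.
\]
Boundedly many steps cover all cases. If $x_0\notin\cR$, then \eqref{goal} is trivial whatever $\beta$ and $\Theta$ are, because $B(x_0,\delta(x_0)/2)\subseteq\cE$. This also settles $k=0$. So let $k\geq1$ and $x_0\in\cR$.

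Divide $u$ and $f$ by $\Theta(x_0)\geq1$. This preserves regularity and does not increase $\fm$. Then rescale, so that $\Theta(x_0)=u(x_0)=1$. Write $T=T_{x_0}$.

\subsection{The stopping-time region}

Let $\cC=B(x_0,10\Lambda)\cap\{T\geq t_1/2\}$. By Lemma \ref{l:flat}(1), $\cC\subseteq W_\eta(x_0)$ and
\begin{equation}\label{top}
|u-T|+|\nabla u-\nabla T|+\delta|\nabla^2u|+|A-A(x_0)|+\beta\le\ve^3\quad\text{on }\cC.
\end{equation}
If some $y\in\cC$ is not in $\cR$, the ball $B(y,\delta(y)/2)\subseteq\cE$ gives \eqref{goal}. So we may assume that $\cC$ lies in the open set
\[
\cO=\{y\in\cR:\beta(y)<\ve,\ 1-\ve<\Theta(y)<1+s\}.
\]
By Lemma \ref{l:flat}, on $\overline\cO$ we have
\begin{equation}\label{onO}
\frac1{2\Lambda}\le|\nabla u|\le2\Lambda,\qquad\frac\rho2\le\delta\le2\rho,\qquad u\sim\delta,\qquad u|\nabla^2u|+u|\nabla A|\lec\ve.
\end{equation}
In particular, gradient lines in $\overline\cO$ have speed at most $2\Lambda$.

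Let $\Sigma=\{y\in B(x_0,5\Lambda):T(y)>1/2,\ u(y)=1\}$. Follow the gradient line down from each point of $\Sigma$ until it first leaves $\cO$. This happens at a level bounded away from zero, since $\overline\cR$ is compact in $\Omega$. Let $Z$ be the set of exit points, and let $D$ be the open set swept out strictly between $\Sigma$ and $Z$. By \eqref{top}, the lines stay in $\cC$ while $u\geq t_1$. So $u<t_1$ on $Z$. Also $D\cup Z\subseteq B(x_0,7\Lambda)$.

The region $D$ sees few cubes of $\cB$. Precisely, if $w\in D\cup Z$, $u(w)\le r$ and $|y-w|\le r$, then
\begin{equation}\label{count}
\cN(y,\delta(x_0))\le\cN(y,r)+C.
\end{equation}
To see this, let $r<\ell(P)<1$ and $y\in C_3B_P$. Let $w'$ be the point at level $\ell(P)$ on the line through $w$. Then $w'\in\cO$, $\rho(w')\sim\ell(P)$ and $\dist(w',P)\lec C_3\ell(P)$. Apply Lemma \ref{l:flat}(1) at $w'$, with $K'$ large and $\tau$ small in terms of $\ve_*$. It shows that $\{T_{w'}>u(w')/K'\}$ is an $(\ve_*,K_0)$-half-space for $P$. Thus $P\notin\cB$, and \eqref{count} follows.

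By Vitali's lemma, choose finitely many disjoint balls $B_j=B(z_j,r_j)$, with $z_j\in Z$ and $r_j=8\Lambda u(z_j)$, such that the $5B_j$ cover $B(z,8\Lambda u(z))$ for every $z\in Z$. Since $\delta(z_j)\le r_j/2$, ADR gives
\begin{equation}\label{pack}
r_j^d\sim\sigma(B_j),\qquad\sum_jr_j^d\lec1.
\end{equation}
If $z_j\in\cR$, Lemma \ref{l:dichotomy} applies at $z_j$. Call $j$ {\it low} if $z_j\in\cR$ and (down) holds. We claim that
\begin{equation}\label{low}
\Theta<1-s\quad\text{on }D\cap6B_j\cap\{u\geq\kappa r_j\}\quad\text{if $j$ is low.}
\end{equation}

It suffices to show that a point $y$ of this set lies in $\cC_K(z_j)$. For $0\le t\le1$, let $y_t$ be the point at level $\max\{t,u(y)\}$ on the line through $y$. Define $z_t$ from $z_j$ in the same way. Then $\kappa u(z_t)\le u(y_t)\lec u(z_t)$ and $|y_t-z_t|\lec u(z_t)$. So if the ratio $T_{z_t}(y_t)/u(y_t)$ is at least $1/2$, then $y_t\in\cC_K(z_t)$. In that case Lemma \ref{l:flat}(1), with $\tau=\kappa/4$, shows that the ratio is at least $3/4$. The ratio is continuous in $t$, and is close to $1$ at $t=1$ by \eqref{top}. It is therefore at least $3/4$ at $t=0$, which proves \eqref{low}.

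We now build a cutoff. Let $\xi_0$ be the projection of $x_0$ onto $\{T=0\}$. Let $0\le\varphi\le1$ be a smooth bump, supported in $B(\xi_0,\rho(x_0)/2)$ and equal to $1$ on $B(\xi_0,\rho(x_0)/4)$. Let $0\le\chi_j\le1$ be $r_j^{-1}$-Lipschitz, equal to $0$ on $5B_j$ and to $1$ off $6B_j$. Set
\[
\psi=1_D\,\varphi\,\min_j\chi_j.
\]

To see that $\psi$ is Lipschitz, let $y\in\p D\cap\supp\varphi$. A limit of lines in $D$ joins $y$ to a point of $\overline\Sigma$ within distance $4\Lambda$ of $x_0$. By \eqref{top}, that point lies in $\Sigma$ and differs from $y$. Since $y\notin D$, this line contains a point $z\in Z$ with $u(z)\geq u(y)$. Then $|y-z|\le2\Lambda u(z)$, so $y$ lies in some $5B_j$. Thus $\varphi\min_j\chi_j$ vanishes on $\p D$, as required.

On $D\cap6B_j$ we have $u\lec r_j\lec t_1$. Hence $\psi=\varphi$ on $D^+:=D\cap\{u\geq\kappa\}$, which is a subset of $\cC$. Using \eqref{pack}, we also get
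\begin{equation}\label{psi}
|\nabla\psi|\le|\nabla\varphi|+\sum_jr_j^{-1}1_{6B_j},\qquad u|\nabla\psi|\lec1,\qquad\int|\nabla\psi|\lec1.
\end{equation}

\subsection{Integration by parts}

Write
\[
V=A\nabla u,\qquad b=b(A,\nabla u),\qquad I=\int u\psi^2|\nabla^2u|^2,\qquad\cA=\int_D\frac{\fa^2}\delta\le\fm(D).
\]
Let $\Phi(t)$ be either $(t-1)^2$ or $(t-1+s)_+^2$. Below, $\Phi$ and its derivatives are evaluated at $\Theta$. On $D$ we have $0\le\Phi''\le2$, $|\Phi'|\lec\ve$ and $(\Phi')^2=2\Phi\Phi''$.

\begin{lemma}\label{l:ibp}
With $J=\int u\psi^2\Phi''|\nabla\Theta|^2$,
\begin{equation}\label{ibp}
\frac J{2\Lambda}-\int_{D^+}\Phi\,V\cdot\nabla\varphi^2\le C\Big(\int_{D\setminus D^+}\Phi|\nabla\psi|+\ve^3+\ve I+\frac\cA\ve\Big).
\end{equation}
\end{lemma}

\begin{proof}
Test $\dv(V+f)=0$ against $\psi^2\Phi$. Then integrate by parts in the term $\int\psi^2\Phi'\,\nabla u\cdot A^T\nabla\Theta$, taking the derivative off $u$. The result is
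\begin{multline}\label{identity}
\int u\psi^2\Phi''A\nabla\Theta\cdot\nabla\Theta-\int\Phi\,V\cdot\nabla\psi^2\\
=-\int u\Phi'A^T\nabla\Theta\cdot\nabla\psi^2-\int u\psi^2\Phi'\dv A^T\nabla\Theta+\int f\cdot\nabla(\psi^2\Phi).
\end{multline}

We sum over repeated indices and write $p=\nabla u$. Differentiating the equation $A_{kl}u_{kl}+(\p_lA_{lj})p_j=g$ gives
\[
A_{kl}u_{klm}=\p_mg-(\p_m\p_lA_{lj})p_j+O(|\nabla A||\nabla^2u|).
\]
So by the chain rule,
\begin{equation}\label{LTheta}
\dv A^T\nabla\Theta=b\cdot\nabla g+c^{ij}_{kl}\,\p_k\p_lA_{ij}+O(|\nabla^2u|^2+|\nabla A|^2),
\end{equation}
where, with $\delta_{il}$ the Kronecker symbol,
\[
c^{ij}_{kl}=A_{kl}\frac{p_ip_j}{|p|}-b_k\delta_{il}p_j.
\]
The $O$-term contributes $\lec\ve(I+\cA)$ to \eqref{identity}.

The reason for using $\Theta$ is the following cancellation, which comes from \eqref{euler}:
\[
c^{ij}_{kl}p_kp_l=(\Theta-b\cdot p)\,p_ip_j=0.
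\]
Fix $i,j$ and drop them from the notation for $c$. Split $c=c'+c''$, with $c''_{kl}=p_kp_mc_{ml}/|p|^2$. Then $p_kc'_{kl}=0$ and $c''_{kl}p_l=0$. Integrate by parts in $x_k$ for $c'$, and in $x_l$ for $c''$. The terms in which the derivative falls on $u$ vanish, so
\[
\int u\psi^2\Phi'c_{kl}\p_k\p_lA_{ij}=-\int u\,\p_k(\psi^2\Phi'c'_{kl})\,\p_lA_{ij}-\int u\,\p_l(\psi^2\Phi'c''_{kl})\,\p_kA_{ij}.
\]
Similarly, since $b\cdot\nabla u=\Theta$ and $g=-\dv f$,
\[
\int u\psi^2\Phi'\,b\cdot\nabla g=-\int f\cdot\nabla(\psi^2\Phi'\Theta)-\int ug\dv(\psi^2\Phi'b).
\]
These two expressions, and the last term of \eqref{identity}, are bounded in absolute value by
\[
C\int\fa\Big(\ve|\nabla\psi|+\psi^2\Phi''|\nabla\Theta|+\ve\psi^2(|\nabla^2u|+|\nabla A|)\Big)\le\frac J{4\Lambda}+C\Big(\ve^3+\ve I+\frac\cA\ve\Big).
\]
Here we used Young's inequality and \eqref{psi}.

It remains to treat the first term on the right of \eqref{identity}. On $D^+$ we have $u|\nabla\Theta|\lec\ve^3$ by \eqref{top} and \eqref{R2}, so that part is $O(\ve^3)$. By $(\Phi')^2=2\Phi\Phi''$ and \eqref{psi}, the part over $D\setminus D^+$ is at most $J/(4\Lambda)+C\int_{D\setminus D^+}\Phi|\nabla\psi|$. The same integral controls $\int_{D\setminus D^+}\Phi\,V\cdot\nabla\psi^2$.
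\end{proof}

\begin{lemma}\label{l:energy}
We have $I\lec\ve^2+\cA/\ve$.
\end{lemma}

\begin{proof}
Taking $\Phi(t)=(t-1)^2$ in \eqref{ibp} gives
\begin{equation}\label{gradTheta}
\int u\psi^2|\nabla\Theta|^2\lec\ve^2+\ve I+\cA/\ve.
\end{equation}
We recover the full Hessian from $\nabla\Theta$ by a Hardy inequality along $b$. Let $A^s$ be the symmetric part of $A$, and let $q=A^s\nabla u_j\cdot\nabla u_j\sim|\nabla^2u|^2$. By \eqref{euler},
\[
I\sim\int\psi^2q\,b\cdot\nabla(u^2)=-\int u^2q\dv(\psi^2b)-\int\psi^2u^2\,b\cdot\nabla q.
\]
Moreover,
\[
b\cdot\nabla q=2A^s\nabla u_j\cdot\nabla(b\cdot\nabla u_j)+O\big(|\nabla^2u|^2(|\nabla^2u|+|\nabla A|)\big).
\]
Integrate by parts once more, taking the gradient off $b\cdot\nabla u_j$, and use
\[
b\cdot\nabla u_j=\p_j\Theta+O(|\nabla A|),\qquad|\dv A^s\nabla u_j|\lec|\nabla g|+|\nabla^2A|+|\nabla A||\nabla^2u|.
\]
This yields
\[
I\lec\int u^2|\nabla^2u|^2|\nabla\psi|+\int\psi^2u^2|\nabla^2u|^2(|\nabla^2u|+|\nabla A|)+\int\psi^2|\nabla^2u|\,(u|\nabla\Theta|+\fa).
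\]
By \eqref{onO} and \eqref{psi}, the first two terms are $O(\ve^2+\ve I)$. Since $I$ is finite, Young's inequality gives $I\lec\ve^2+\int u\psi^2|\nabla\Theta|^2+\cA$. Combine this with \eqref{gradTheta}.
\end{proof}

\subsection{The induction step}

Now take $\Phi(t)=(t-1+s)_+^2$, so that $\Phi\le4s^2$ on $D$.

By \eqref{top}, the line ascending from a point of $\supp\varphi\cap\{T\geq2\kappa\}$ stays in $\cC$ until it meets $\Sigma$. So within $\supp\varphi$, the set $D^+$ lies between $\{T\geq2\kappa\}$ and $\{T>0\}$. On $D^+$ we have $\Phi=(s+O(\ve^3))^2$ and $V=A(x_0)\nabla T+O(\ve^3)$. By the divergence theorem and $\Theta(x_0)=1$,
\[
-\int_{T>0}A(x_0)\nabla T\cdot\nabla\varphi^2=\int_{T=0}\varphi^2\,d\mathscr H^d\gec1.
\]
Hence the left side of \eqref{ibp} is $\gec s^2$.

On the other hand, \eqref{low}, \eqref{psi}, \eqref{thin} and \eqref{pack} give
\[
\int_{D\setminus D^+}\Phi|\nabla\psi|\lec s^2\Big(\kappa+\sum_{j\text{ not low}}r_j^d\Big).
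\]
Using Lemma \ref{l:energy}, we conclude that
\[
1\lec\kappa+\frac{\ve^3}{s^2}+\frac{\cA}{\ve s^2}+\sum_{j\text{ not low}}r_j^d,
\]
with a constant independent of $\kappa$ and $\ve$. The first two terms are negligible by our choice of parameters, since $\ve^3/s^2=16C_K^2\ve$. This leaves two cases.

\medskip
\noindent{\bf Case 1.} Suppose $\cA\gec\ve s^2$. By \eqref{count} with $y=w$ and $r=u(w)$, we have $D\subseteq Y(x_0,C)$. Since $\fm(D)\geq\cA$, \eqref{goal} follows.

\medskip
\noindent{\bf Case 2.} Suppose $\sum_{j\text{ not low}}r_j^d\gec1$. For such $j$, let $x_j=z_j$ if $z_j\notin\cR$. Otherwise let $x_j$ be the point given by (up). In the first situation $x_j\in\cR^*\setminus\cR$. In the second, $\beta(x_j)<\ve'$ and $\Theta(x_j)>(1+s/2)\Theta(x_0)$, so the induction hypothesis for the original $u$ applies at $x_j$.

In both situations $\delta(x_j)\gec\eta r_j$, and for the original measure $\fm$,
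\[
\fm(Y_j)\geq c_{k-1}\delta(x_j)^d,\qquad Y_j:=Y(x_j,N_{k-1})\subseteq B(z_j,Cr_j/\theta).
\]
By the choice of $t_1$, these balls lie in $B(x_0,C_0\delta(x_0))$. By \eqref{count}, $Y_j\subseteq Y(x_0,N_k)$ with $N_k=N_{k-1}+C(\eta,\theta)$. By Vitali's lemma and \eqref{pack}, there is a disjoint subfamily of the balls $B(z_j,Cr_j/\theta)$ with $\sum r_j^d\gec\theta^d$. Summing over it gives \eqref{goal}. This completes the proof of Lemma \ref{l:main}.

\section{Proof of Theorem \ref{thmii}: Part III}

We return to measurable coefficients. Let $\alpha(x)$ be defined like $\alpha_A(x)$, but with the ball $B(x,\delta(x)/4)$. Then
\begin{equation}\label{alpha}
\alpha(x)\lec\alpha_A(y)\quad\text{for }y\in B(x,\delta(x)/10).
\end{equation}

\begin{lemma}\label{l:smooth}
Let $u_0\geq0$ be continuous on $\R^n$, zero outside $\Omega$, and in $W^{1,2}_{\rm loc}(\Omega)$. There are a smooth matrix $\tilde A$ with the same ellipticity constant, and a continuous $u\geq0$ that is smooth in $\Omega$ and zero outside, with the following property. Put $g=\dv\tilde A\nabla u$ and $f=A\nabla u_0-\tilde A\nabla u$. If $\dv A\nabla u_0=0$ in $B(x,\delta(x)/2)$, then at $x$
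\begin{gather*}
u\sim u_0,\qquad\delta^k|\nabla^ku|\lec u\ \ (k\le3),\qquad\delta|\nabla\tilde A|+\delta^2|\nabla^2\tilde A|\lec\alpha,\\
\delta|g|+\delta^2|\nabla g|+\Big(\fint_{B(x,\delta(x)/1000)}|f|^2\Big)^{1/2}\lec\alpha\,\frac u\delta.
\end{gather*}
\end{lemma}

\begin{proof}
Take a Whitney partition of unity $\varphi_i$ subordinate to balls $B_i=B(x_i,\delta(x_i)/100)$. Let $A_i$ be the mean of $A$ on $4B_i$. Let $u_i$ solve $\dv A_i\nabla u_i=0$ in $4B_i$ with boundary values $u_0$. Set $\tilde A=\sum\varphi_iA_i$ and $u=\sum\varphi_iu_i$.

Normalize so that $\delta(x)=1$ and $u_0(x)=1$; the case $u_0(x)=0$ is trivial. Consider the balls $B_i$ that meet $B(x,1/1000)$. For these, $|A_i-A_j|\lec\alpha(x)$, and $u_i\sim1$ by Harnack's inequality and the maximum principle. This gives the first line of estimates.

The function $w_i=u_0-u_i\in W_0^{1,2}(4B_i)$ satisfies
\[
\dv A_i\nabla w_i=\dv(A_i-A)\nabla u_0,\qquad\dv A\nabla w_i=\dv(A_i-A)\nabla u_i.
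\]
In a ball, a constant coefficient equation with bounded right side and zero boundary values has a Lipschitz solution. So by duality the first equation gives
\[
\|w_i\|_{L^1(4B_i)}\lec\|(A_i-A)\nabla u_0\|_{L^1(4B_i)}\lec\alpha(x).
\]
Since $\nabla u_i$ is bounded on $2B_i$, Caccioppoli's inequality for the second equation, in its form with the $L^1$ norm on the right, gives $\|w_i\|_{W^{1,2}(B_i)}\lec\alpha(x)$. The bound for $f$ follows from
\[
f=\sum\varphi_i\big(A\nabla w_i+(A-\tilde A)\nabla u_i\big)+\tilde A\sum w_i\nabla\varphi_i.
\]
Finally, suppose $x\in B_i\cap B_j$. Interior estimates show that $u_i-u_j$ and its derivatives are $O(\alpha(x))$ at $x$. So the same holds for $u-u_i$, as it does for $\tilde A-A_i$. This bounds $g$ and $\nabla g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmii}]
Take the corona decomposition of Definition \ref{d:corona}. Let $H$ be large; it will be chosen last. Call $Q$ {\it good} if it is $H$-interior and $\alpha\le1/H$ on $\{y\in\Omega\cap HB_Q:\delta(y)\geq\ell(Q)/H\}$. By \eqref{interior}, \eqref{alpha} and the hypothesis on $\alpha_A$, the other cubes form a Carleson family.

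Fix a tree $S$ and a good cube $Q\in S$. The pole $x_S$ is far from $Q$, since $\delta(x_S)\gec H\ell(Q)$. Use the first estimate in \eqref{green}, and cover the relevant surface ball by cubes of comparable size, all of which lie in $S$. This gives
\begin{equation}\label{upper}
t_S^{-1}G(x_S,y)\lec\delta(y)+H^{-1/2}\ell(Q)\quad\text{for }y\in H^{1/2}B_Q.
\end{equation}
The second estimate in \eqref{green} gives $y_Q\in2B_Q$ with $t_S^{-1}G(x_S,y_Q)\gec\ell(Q)$. By \eqref{upper}, $y_Q\in U_Q$ if $C_1$ is large. None of these constants depends on $H$.

Let $u_0$ be a large fixed multiple of $t_S^{-1}G(x_S,\cdot)$, truncated at a level that affects only $B(x_S,\delta(x_S)/2)$. Apply Lemma \ref{l:smooth} to $A^T$ and $u_0$, obtaining $\tilde A$, $u$ and $f$. We choose the multiple so that $u(y_Q)\geq C_2\delta(y_Q)$. By \eqref{upper} there is $M$, independent of $H$, with the following property: given $\eta$, if $H$ is large, then all points of $\overline{U_Q}$ are $\eta$-regular for $(\tilde A,u)$.

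Choose $C_3$ so that $B(y,4C_0\delta(y))\subseteq C_3B_Q$ for $y\in U_Q$. This fixes $K_0$. Given $\ve_*$, take $\ve',\eta,c,N$ from Lemma \ref{l:main}, and then choose $H$. For $\ell_0>0$ let
\[
\cR_S=\bigcup\{U_Q:Q\in S\text{ good},\ \ell(Q)\geq\ell_0\}.
\]
Let $\fm_S$ be the corresponding measure from Section \ref{s:II}.

We claim that $\fm=\sum_S\fm_S$ is Carleson, uniformly in $\ell_0$. The sets $\cR_S$ are disjoint, because good cubes are $H$-interior. On them $u\lec\delta$. So by Lemma \ref{l:smooth} and Fubini's theorem, the terms $\fa^2\,dx/\delta$ are controlled by the Carleson measure $\alpha_A^2\,dx/\delta$.

Next let $y\in\cR_S^*\setminus\cR_S$. Then $y\in U_P$ for a cube $P$ that is $H$-close to a good cube of $S$ of side at least $\ell_0$. Hence $P\in S$, and either $P$ is not good or $\ell_0/H\le\ell(P)<\ell_0$. These cubes form a Carleson family. Each belongs to only one tree, and the balls $B(y,\delta(y)/2)$ with $y\in U_P$ carry mass $\lec\sigma(P)$. This proves the claim.

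Now let $Q\in\cB$ be good, with $\ell(Q)\geq\ell_0$. Apply Lemma \ref{l:flat}(3) at $y_Q$, and then Lemma \ref{l:main} at the point $x'$ that it provides. Since $\delta(x')\gec\eta\ell(Q)$, there are $N'$ and $c'>0$, depending on $\ve_*$, such that
\[
\fm(Y_Q)\geq c'\sigma(Q),\qquad Y_Q:=\{y\in\Omega\cap C_3B_Q:\cN(y,\ell(Q))\le N'\}.
\]
No point $y$ lies in more than $N'$ of the sets $Y_Q$ with $Q\in\cB$. Indeed, among finitely many such cubes, let $Q$ be a largest; then all of them are counted by $\cN(y,\ell(Q))$. So for $R\in\cD$,
\[
\sum_{\substack{Q\in\cB\text{ good}\\ Q\subseteq R,\ \ell(Q)\geq\ell_0}}\sigma(Q)\le\frac{N'}{c'}\,\fm(2C_3B_R)\le C(\ve_*)\,\sigma(R).
\]
Let $\ell_0\to0$ and add the cubes that are not good. We find that $\cB$ is Carleson, and Lemma \ref{l:WHSA} shows that $E$ is UR.
\end{proof}

\section{The proof of Theorem \ref{thmiii}}

We begin with (2). By Poincar\'e's inequality, a DKP operator satisfies the coefficient hypothesis of Theorem \ref{thmii}. So if $\omega_L$ is weak-$A_\infty$, then $E$ is UR. The weak local John condition follows from Theorem \ref{thmi}(2).

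The converse is known (see the introduction of \cite{MPT22}), and we recall why. By \cite[Theorem 1.5]{AHMMT20}, the two geometric conditions give interior big pieces of chord-arc domains. That is, each $x$ with $\delta(x)<\diam E$ is a corkscrew point of a chord-arc domain $\Omega_x\subseteq\Omega$ of diameter $\lec\delta(x)$, with $\sigma(\p\Omega_x)\gec\delta(x)^d$. Here chord-arc means uniform, with exterior corkscrews and ADR boundary. The operator $L$ is DKP in $\Omega_x$, so its elliptic measure there is $A_\infty$ by \cite{KP01,DJ90}; see also \cite{HMMTZ21}. The maximum principle and Lemma \ref{l:BL} then show that $\omega_L$ is weak-$A_\infty$.

For (1), we first observe that $\omega_L$ is $A_\infty$ if and only if it is doubling and weak-$A_\infty$. To deduce \eqref{weak} from $A_\infty$, cover $B\cap E$ by boundedly many balls of radius $r_B/M_0$ centered in it. For the other direction, apply \eqref{weak} to a similar cover by balls of radius $\min\{a,1\}r_B/4$, and then use \eqref{doubling}.

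By Theorem \ref{thmi}(1), doubling is equivalent to semi-uniformity. A semi-uniform domain has corkscrews and satisfies the weak local John condition. So by (2), for such a domain weak-$A_\infty$ is equivalent to $E$ being UR. This proves (1).

\appendix

\section{The exponent two is sharp}

We prove Proposition \ref{p:example}. Replacing a circle by a necklace of small circles destroys flatness, but raises the density of harmonic measure. We lower the density again by wrinkling the circles. Wrinkles of slope $a$ on about $a^{-2}$ scales are enough for this, and they cost only $a^{p-2}$ in the Carleson norm with exponent $p$. As in \cite{CFK81}, the operator is a quasiconformal image of the Laplacian. Write $\bD_r=\{z\in\bC:|z|<r\}$ and $\bT=\p\bD_1$.

\begin{lemma}\label{l:wrinkle}
Fix $\lambda>1$. For small $a>0$ there is a diffeomorphism $g$ of $\bC$, equal to the identity outside $\{1/2<|z|<3/2\}$, with the following properties. The constants depend only on $\lambda$.
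\begin{enumerate}
\item $g$ is bi-Lipschitz, and near $\bT$ it is conformal with $\lambda/2<|g'|<2\lambda$.
\item The matrix $A_g=Dg\,Dg^T/\det Dg$ satisfies $|A_g-I|+\dist(\cdot,\bT)|\nabla A_g|\lec a$.
\item $\int_{B\cap\{A_g\neq I\}}\dist(z,\bT)^{-1}\,dz\lec a^{-2}r_B$ for every disc $B$ centered on $\bT$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the coordinate $w$, where $z=e^{iw}$. Define $q$ by $1/q=\fint_0^{2\pi}\cos(a\cos t)\,dt$, so that $q-1\sim a^2$. The entire function $h(w)=\int_0^w(qe^{ia\cos\zeta}-1)\,d\zeta$ is $2\pi$-periodic, and it is $O(a)$ for $|\operatorname{Im}w|\le3$. Let $\chi$ be a cutoff equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For an integer $N$, put
\[
g_N(w)=w+N^{-1}\chi(N\operatorname{Im}w)\,h(Nw).
\]
Then $|Dg_N-I|+N^{-1}|D^2g_N|\lec a$, and $g_N$ is the identity for $|\operatorname{Im}w|\geq2/N$. For $|\operatorname{Im}w|<1/N$ it is conformal, with $|g_N'|=q\exp O(aN|\operatorname{Im}w|)$.

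Take an integer $N\geq a^{-2}$, and let $k\sim a^{-2}$ be the least integer with $q^k\geq\lambda$. Set $g=g_N\circ g_{N^2}\circ\dots\circ g_{N^k}$. At any point, only the first factor that acts nontrivially can fail to be conformal. Each later factor $g_{N^j}$ acts at height at most $2N^{-j-1}$, so it multiplies lengths by $q\exp O(a/N)$. This gives (1), and with Koebe's theorem it gives (2). Finally, $A_g=I$ outside the $k$ layers $N^{-j}\le|\operatorname{Im}w|\le2N^{-j}$, which gives (3).
\end{proof}

\noindent{\bf The planar set.} Fix $c$ small and then $\lambda$ large, as specified below. Let $g_j$, $j\ge0$, be the map of Lemma \ref{l:wrinkle} with $a=a_j=2^{-j}a_0$. Let $P_j(z)=(z^{N_j}-1)/c$. Its inverse branches on $\bD_4$ are
\[
\phi_{j,\zeta}(z)=\zeta(1+cz)^{1/N_j},\qquad\zeta^{N_j}=1.
\]
They have disjoint images, of diameter $\sim c/N_j$. Choose $N_{j+1}\to\infty$ so large that the sets $\phi_{j+1,\zeta}(\bD_4)$ lie well inside a thin annulus about $\bT$ on which Lemma \ref{l:wrinkle}(1) holds for $g_j$.

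For a word $w=\zeta_1\cdots\zeta_j$, put $\phi_w=\phi_{1,\zeta_1}\circ\dots\circ\phi_{j,\zeta_j}$ and $m_j=(N_1\cdots N_j)^{-1}$. Let $J_0=\bigcap_j\bigcup_{|w|=j}\phi_w(\overline{\bD_2})$ and $J_j=P_j(J_{j-1})$. By symmetry, the harmonic measure $\mu_j$ of $J_j$ with pole at $\infty$ gives equal mass to all pieces of the same generation.

Define conformal maps $\psi_w$ on $\bD_4$ by $\psi_\emptyset=\mathrm{id}$ and
\[
\psi_{w\zeta}=\psi_w\circ g_w\circ\phi_{j+1,\zeta},\qquad g_w=\begin{cases}g_j&\text{if }D_w:=|\psi_w'(0)|/m_j<1,\\ \mathrm{id}&\text{otherwise,}\end{cases}
\]
where $j=|w|$. By Koebe's theorem, $D_{w\zeta}/D_w$ is comparable to $c\lambda$ in the first case and to $c$ in the second, with absolute constants. Choose $c$ so that the second ratio is at most $1$, and $\lambda$ so that the first is at least $1$. Then $D_w\sim1$ for all $w$.

Since $g_w$ is the identity off $\bD_{3/2}$, the formulas
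\[
\Psi\circ\phi_w=\psi_w\circ g_w\quad\text{on }\bD_4\setminus\bigcup_\zeta\phi_{j+1,\zeta}(\bD_{3/2})
\]
are consistent. They define a homeomorphism $\Psi$ of $\bC$ that is the identity off $\bD_2$ and a diffeomorphism off $J_0$. Let $E_0=\Psi(J_0)$ and $\nu=\Psi_*\mu_0$.

On $\bD_3$, the map $m_j^{-1}\psi_w\circ g_w$ is uniformly bi-Lipschitz. So $E_0\cap\psi_w(\bD_4)$ consists of $N_{j+1}$ pieces of mass $m_{j+1}$, with diameter and spacing $\sim m_{j+1}$. They are strung along a bi-Lipschitz image of a circle of radius $m_j$, at distance $\gec m_j$ from the rest of $E_0$. It follows that $\nu(B(\xi,r))\sim r$ for $\xi\in E_0$ and $r\le1$. It also follows that, for large $j$ and every $\xi\in E_0$, the set $E_0\cap B(\xi,Cm_j)$ is not within $c'm_j$ of any line, where $c'>0$ is fixed.

Let $A_0=(D\Psi\,D\Psi^T/\det D\Psi)\circ\Psi^{-1}$ and $\delta_0=\dist(\cdot,E_0)$. A function $u$ solves $\dv A_0\nabla u=0$ exactly when $u\circ\Psi$ is harmonic. We have $A_0=I$ except on the sets $\psi_w\circ g_w(\{A_{g_w}\neq I\})$. On these, $|A_0-I|+\delta_0|\nabla A_0|\lec a_{|w|}$, by Lemma \ref{l:wrinkle}(2) and Koebe's theorem. For a disc $B$ centered on $E_0$, Lemma \ref{l:wrinkle}(3) bounds the contribution of each generation, and we get
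\[
\int_B\frac{(|A_0-I|+\delta_0|\nabla A_0|)^p}{\delta_0}\lec\sum_ja_j^{p-2}\,r_B\lec_pr_B\qquad(p>2).
\]

\medskip
\noindent{\bf Its elliptic measure.} We claim that the elliptic measure $\omega_0$ of $A_0$ satisfies
\begin{equation}\label{kernel}
\omega_0^x\lec\nu/\min\{\delta_0(x),1\}.
\end{equation}
For $|x|\geq2$ this is Harnack's inequality. Otherwise write $\Psi^{-1}(x)=\phi_w(z)$, with $z\in\bD_2$ and $j=|w|$ maximal. Put $P=P_{j+1}$, $N=N_{j+1}$ and $t=\dist(z,J_j)$. Then $|P(z)|\geq2$, $t\gec1/N$ and $\delta_0(x)\lec m_jt$.

There are $\gec Nt$ roots of unity $\zeta$ with $|\zeta z-z|<t/2$. Let $F\subseteq J_j$ lie in one piece of the first generation. By Harnack's inequality and rotation invariance, harmonic measure satisfies
\[
Nt\,\omega_{J_j}^z(F)\lec\sum_{\zeta^N=1}\omega_{J_j}^{\zeta z}(F)=\omega_{J_{j+1}}^{P(z)}(P(F))\lec\mu_{j+1}(P(F))=N\mu_j(F).
\]
Thus $\omega_{J_j}^z\lec\mu_j/t$. Now let $F\subseteq J_0$ lie in one piece of generation $j$, and let $F'$ be its image under $P_j\circ\dots\circ P_1$. Then
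\[
\omega_{J_0}^{\phi_w(z)}(F)\le\omega_{J_j}^z(F')\lec\frac{\mu_j(F')}t=\frac{\mu_0(F)}{m_jt}.
\]
This proves \eqref{kernel}.

\medskip
\noindent{\bf Lifting to $\R^{d+1}$.} Let $\pi(z,y)=e^{iz}$ on $\bC\times\R^{d-1}$, and let $E=\pi^{-1}(E_0)$. Let $A$ be the conformal pullback of $A_0$ in the variable $z$, and the identity in $y$. The set $E$ is ADR at all scales, so $\Omega=E^c$ has corkscrews. It is not UR, because for infinitely many $j$ no cube of side $\sim m_j$ is flat in the sense of Lemma \ref{l:HMM}. The estimates for $A_0$ carry over to $A$.

Both $E$ and $A$ are invariant under the translation group $\mathscr G=2\pi\mathbb Z\times\R^{d-1}$, and $\pi_*\omega^x=\omega_0^{\pi(x)}$. The elements of $\mathscr G$ of length less than $\delta(x)/2$ have Haar measure $\sim\delta(x)^{d-1}\max\{\delta(x),1\}$. Write $|\cdot|$ for Haar measure on the fibers of $\pi$. By Harnack's inequality and \eqref{kernel}, for $F\subseteq E$,
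\begin{align*}
\delta(x)^{d-1}\max\{\delta(x),1\}\,\omega^x(F)&\lec\int_{\mathscr G}\omega^{x+\gamma}(F)\,d\gamma\\
&=\int|F\cap\pi^{-1}(\xi)|\,d\omega_0^{\pi(x)}(\xi)\lec\frac{\sigma(F)}{\min\{\delta(x),1\}}.
\end{align*}
So $\omega^x\lec\sigma/\delta(x)^d$. By \eqref{bourgain} and Lemma \ref{l:BL}, $\omega_L$ is weak-$A_\infty$. This proves Proposition \ref{p:example}.

\end{document}
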